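# A unique Euler limit beyond shocks for the Leroux lattice gas and multi-species exchange processes, without artificial viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fritz and Tóth proved that their two-component lattice gas, with added stirring of intensity $\sqrt n\ll\kappa\ll n$, approaches the set of entropy solutions of the Leroux system. They left uniqueness open. We prove convergence to a single deterministic solution, for all times, for arbitrary measurable initial profiles, and for every $0\le\kappa\ll n$. In particular, no added stirring is needed. The result holds for exchange processes with any number of species. We also prove that entropy solutions of the limiting systems are unique, with no assumption of smallness, bounded variation, strict hyperbolicity or Oleinik type.

## 1. Introduction

### 1.1 The model

Fix $N\ge2$ species, real numbers $v_1<\dots<v_N$, and rates $r(b,c)\ge0$ with $r(c,c)=0$ and
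$$r(b,c)-r(c,b)=v_b-v_c .\tag{1}$$
A configuration is $\omega\in\{1,\dots,N\}^{\mathbb Z/n\mathbb Z}$, and $\omega^j$ is $\omega$ with $\omega_j$ and $\omega_{j+1}$ exchanged. In Euler time the generator is
$$\mathcal GF(\omega)=n\sum_j\big(r(\omega_j,\omega_{j+1})+\kappa\big)\big(F(\omega^j)-F(\omega)\big),\qquad \kappa=\kappa_n\ge0 .$$
Let $\mathcal P\subset\mathbb R^N$ be the simplex of probability vectors, with vertices $e_c$, and let $\mathbb T=\mathbb R/\mathbb Z$. The expected limit is the system of $N-1$ conservation laws
$$\partial_tp+\partial_xf(p)=0,\qquad f_c(p)=p_c\,(v_c-V(p)),\qquad V(p)=\sum_cv_cp_c .\tag{2}$$

The model of [FT] has species $c\in\{-1,0,1\}$, drifts $v_c=-c$, rates $r(b,c)=(c-b)_+$, and $\kappa=n\sigma(n)$. With $\rho=p_0$ and $u=p_1-p_{-1}$, (2) is the Leroux system
$$\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_tu+\partial_x(\rho+u^2)=0 .$$
Condition (1) also covers the two-species TASEP with rates $\alpha,\beta>0$ and $1$, when $\alpha+\beta=1$.

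### 1.2 Previous results

*Particle systems.* For fixed rates, Tóth and Valkó [TV] proved the Euler limit as long as the solution is smooth. Rezakhanlou's theorem [R] goes beyond shocks, but concerns attractive systems with one conservation law.

For the Leroux gas, Fritz and Tóth [FT] assume $n^{-1/2}\ll\sigma\ll1$ and use blocks of size $n^{2/3}\sigma^{1/3}\ll l\ll n\sigma$. They prove that the block averages are tight in $L^1$ and that limit laws are concentrated on entropy solutions. Later work on this model and its variants [FN, F, BFN] keeps the strong stirring, and identifies a unique limit in variants with a single conservation law. For general $N$, Schütz and Zahra [SZ] construct Riemann invariants and solve the Riemann problem for (2), without proving the hydrodynamic limit.

*The equation.* For strictly hyperbolic, genuinely nonlinear Temple systems, Bressan and Goatin [BG] proved uniqueness of $L^\infty$ solutions under an Oleinik-type condition. Fritz and Tóth note that such conditions are out of reach of their method. The recent uniqueness theorems for general $2\times2$ systems [BMV, CFK] require small data, decay of the total variation, and additional regularity. Moreover, (2) can lose strict hyperbolicity on the boundary of $\mathcal P$.

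### 1.3 New results

For $d\in\mathbb R^N$ define the rational function of $a$
$$S_a(d)=\sum_c\frac{d_c}{v_c-a},$$
where terms with $d_c=0$ are omitted. Put $L=v_N-v_1$. Let $\mathbb A$ be the set of rational numbers in $(v_1,v_N)$ other than the $v_c$.

An *entropy solution* with datum $p^{\rm in}$ is a weak solution $p:(0,\infty)\times\mathbb T\to\mathcal P$ of the Cauchy problem for (2) such that, in distributions on $t>0$,
$$\partial_t|S_a(p)|+\partial_x\big((a-V(p))\,|S_a(p)|\big)\le0\qquad(a\in\mathbb A).\tag{3}$$

**Theorem 1.** *Every measurable $p^{\rm in}:\mathbb T\to\mathcal P$ has exactly one entropy solution. A $\mathcal P$-valued weak solution satisfies (3) if and only if it satisfies Lax's inequality for every convex $C^2$ entropy pair on $\mathcal P$.*

**Theorem 2.** *Let $\kappa_n\ge0$ with $\kappa_n/n\to0$. Suppose that $\frac1n\sum_j\psi(j/n)e_{\omega_j(0)}\to\int\psi\,p^{\rm in}$ in probability for every $\psi\in C(\mathbb T)$. Let $p$ be the entropy solution, taken weakly continuous in time. Then for all $T<\infty$ and $\psi\in C(\mathbb T)$,*
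$$\sup_{t\le T}\Big|\frac1n\sum_j\psi(j/n)e_{\omega_j(t)}-\int_{\mathbb T}\psi(x)p(t,x)\,dx\Big|\to0\quad\text{in probability}.$$
*Moreover, for every $\mathsf k\in C_c(\mathbb R)$ with $\int\mathsf k=1$ and all block sizes $1\ll l_n\ll n$,*
$$\mathbf E\int_0^T\!\!\int_{\mathbb T}\Big|\frac1{l_n}\sum_{j\in\mathbb Z}\mathsf k\Big(\frac{nx-j}{l_n}\Big)e_{\omega_j(t)}-p(t,x)\Big|\,dx\,dt\to0 .$$

Compared with the main theorem of [FT], the limit is unique, the lower bound on the viscosity is gone, the mesoscopic block size is arbitrary, and so is the number of conservation laws. To my knowledge, the case $\kappa=0$ and the uniqueness statement are new already for the Leroux system.

### 1.4 Method and credit

Let $H_a$ be the potential of the conserved density $S_a(p)$. The flux of $S_a(p)$ vanishes where $S_a(p)$ does. So a spatial extremum of the microscopic $H_a$ can change height only if local equilibrium fails near that extremum, and the entropy bound limits such failures. This gives a maximum principle with a defect measure (Section 6), which replaces the logarithmic Sobolev estimates of [FT]. Sections 3 and 4 show that this principle and one entropy inequality determine the solution.

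Several ingredients come from earlier work.

- For $N=3$, the entropies $|S_a|$ appear in [S, FT]. The zeros of $S_a$ are the Riemann invariants of [SZ].
- Lemma 4 is an instance of the Murat–Tartar div–curl argument.
- Obtaining traces by blow-up and a Liouville theorem follows Vasseur [Vas]. For $2\times2$ systems see [AMT, T].
- Passing from one entropy inequality to a viscosity property of a potential is in the spirit of [DOW].
- The Dirichlet form and block estimates adapt [GPV]. The local entropy computation draws on [K, Var].

Apart from textbook facts, the only results used without proof are (G1) and (G2) in Section 3.

## 2. Height functions

For $p\in\mathcal P$ a direct computation gives
$$S_a(f(p))=1+(a-V(p))S_a(p).\tag{4}$$
Suppose $p$ has $k$ nonzero entries. Then $a\mapsto S_a(p)$ increases from $-\infty$ to $+\infty$ between consecutive poles. It has exactly $k-1$ zeros, all in $(v_1,v_N)$. We also use the following count.

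**(Z)** *Let $d$ be supported in a set $B$ of $k$ species, with $\sum_cd_c=0$. If $S_a(d)$ has $k-1$ distinct zeros outside $\{v_c:c\in B\}$, then $d=0$.*

Indeed, $S_a(d)\prod_{c\in B}(v_c-a)$ is a polynomial of degree at most $k-2$.

**Lemma 3.** *Let $p,p'\in\mathcal P$.*

*(a) If $\sum_cJ_c=0$ and $|1-S_a(J)|\le L|S_a(p)|$ for all $a\in\mathbb A$, then $J=f(p)$.*

*(b) If $S_a(p)S_a(p')\ge0$ for all $a\in\mathbb A$, then $p=p'$.*

*Proof.* (a) By (4), $d=J-f(p)$ satisfies $|S_a(d)|\le2L|S_a(p)|$ on $\mathbb A$. Letting $a\to v_c$ shows that $d_c=0$ whenever $p_c=0$. Also, $S_a(d)$ vanishes at the zeros of $S_a(p)$. Apply (Z).

(b) The two functions have the same sign at all but finitely many real $a$. Their poles are the sign changes from $+$ to $-$, and their zeros are the sign changes from $-$ to $+$. So they have the same poles and zeros. Apply (Z) to $p-p'$. ∎

A *height function* is a Lipschitz map $h$ from $[0,\infty)\times\mathbb R$ or $\mathbb R^2$ to $\mathbb R^N$, with $p:=\partial_xh\in\mathcal P$ a.e. and $\sum_ch_c=x$. It is a *solution* in an open set $O$ if $\partial_th=-f(p)$ a.e. in $O$. Weak solutions with datum $p^{\rm in}$ are exactly the $x$-derivatives of the solutions in $t>0$ that have periodic gradient and initial value $h^{\rm in}(x)=\int_0^xp^{\rm in}$.

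Set $H_a=t+S_a(h)$. By (4), a solution satisfies
$$\partial_xH_a=S_a(p),\qquad \partial_tH_a=-(a-V(p))S_a(p).\tag{5}$$
For $z=(t,x)$ and $s\ne t$ define
$$\Delta_a(z,s)=\operatorname{dist}\Big(H_a(z),\ \{H_a(s,y):|y-x|\le L|t-s|\}\Big),$$
$$\mathrm{Box}(z,s)=[s\wedge t,s\vee t]\times\{y:|y-x|\le(L+1)|t-s|\}.$$
If $h$ is differentiable at $z$ and $\Delta_a(z,s)=o(t-s)$ as $s\uparrow t$, then $|\partial_tH_a|\le L|\partial_xH_a|$ at $z$. Lemma 3(a), with $J=-\partial_th$, therefore gives the following criterion.

**(C)** *If $\Delta_a(z,s)=o(t-s)$ as $s\uparrow t$, for all $a\in\mathbb A$ and a.e. $z\in O$, then $h$ is a solution in $O$.*

**Lemma 4.** *A solution satisfies, in distributions,*
$$\partial_t(h_b\,\partial_xh_c)-\partial_x(h_b\,\partial_th_c)=(v_c-v_b)\,p_bp_c .\tag{6}$$
*Let $h^k$ be locally Lipschitz, with $p^k=\partial_xh^k\in\mathcal P$ and $\partial_th^k+f(p^k)\to0$ in $L^2_{\rm loc}$. If $h^k$ converges locally uniformly to a solution $h$, then $p^k\to p$ in $L^2_{\rm loc}$.*

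*Proof.* The left side of (6) equals $\partial_th_b\,\partial_xh_c-\partial_xh_b\,\partial_th_c$, which gives (6). For $h^k$ the same identity holds with an error tending to zero, and its left side passes to the limit. Hence $p^k_bp^k_c\rightharpoonup p_bp_c$ for $b\ne c$. Since $|p|^2=1-\sum_{b\ne c}p_bp_c$, we get $|p^k|^2\rightharpoonup|p|^2$. Together with $p^k\rightharpoonup p$, this gives strong convergence. ∎

**Lemma 5.** *Let $h$ be a height function, $a\in\mathbb C\setminus\{v_1,\dots,v_N\}$, and $Y=\sum_ch_c/|v_c-a|^2$. Then $(t,x)\mapsto(t,y)=(t,Y(t,x))$ is a bi-Lipschitz change of coordinates, and $\operatorname{Im}H_a=y\operatorname{Im}a$. Where $h$ is a solution, the time derivative at fixed $y$ is*
$$\partial_t\operatorname{Re}H_a=|S_a(p)|^2/\partial_xY\ge0\quad\text{a.e.}$$

*Proof.* Write $a=\alpha+i\beta$, $u_c=v_c-\alpha$ and $\pi_c=p_c/(u_c^2+\beta^2)$. The function $W=\partial_xY=\sum_c\pi_c$ lies between two positive constants, which gives the change of coordinates. The formula for $\operatorname{Im}H_a$ is immediate.

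Put $\bar u=\sum_c\pi_cu_c/W$, so that $S_a(p)=W(\bar u+i\beta)$. At fixed $y$ we have $dx/dt=\bar u+\alpha-V$, and therefore $dh_c/dt=p_c(\bar u-u_c)$. Using $1=\sum_c\pi_c(u_c^2+\beta^2)$,
$$\partial_t\operatorname{Re}H_a=1+\sum_c\pi_cu_c(\bar u-u_c)=W(\bar u^2+\beta^2).\qquad∎$$

## 3. Admissible solutions

Call a solution $h$ on $[0,\infty)\times\mathbb R$ *admissible* if it has the following two properties.

**(A1)** For each $a\in\mathbb A$ there are a Radon measure $m_a$ on $(0,\infty)\times\mathbb R$ and constants $C_\varepsilon$ such that, for all $\varepsilon>0$, all $x$, and all distinct $s,t>0$,
$$\Delta_a(z,s)\le\varepsilon|t-s|+C_\varepsilon\,m_a(\mathrm{Box}(z,s)).$$
Both $s<t$ and $s>t$ are included.

**(A2)** Either (3) holds, or $\partial_t\eta(p)+\partial_xq(p)\le0$ on $t>0$ for the Boltzmann pair
$$\eta(p)=\sum_cp_c\log p_c,\qquad q(p)=\sum_cf_c(p)\log p_c-V(p).\tag{7}$$

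Both functions in (7) are continuous on $\mathcal P$.

**Lemma 6 (Liouville theorem).** *Let $h$ be a height function on $\mathbb R^2$. Let $O$ be either $\mathbb R^2$ or an open half-plane on whose boundary $h$ is affine. Suppose $\Delta_a(z,s)=0$ for all $a\in\mathbb A$ whenever $\mathrm{Box}(z,s)\subset O$. Then $h$ is an affine solution in $O$.*

*Proof.* By (C), $h$ is a solution in $O$. Fix $a\in\mathbb A$, write $H=H_a$, and use the coordinates $(t,y)$ of Lemma 5. In these coordinates $O$ is again the plane or a half-plane, and $H$ is affine on $\partial O$. Since $\partial_xY\ge L^{-2}$,
$$\partial_tH\ge L^{-2}(\partial_yH)^2\quad\text{a.e. in }O.\tag{8}$$

Suppose there are points $(t_0,y_i)\in O$ with $y_1<y_2<y_3$, and a level $k$, such that
$$\max\{H(t_0,y_1),H(t_0,y_3)\}<k<H(t_0,y_2).$$
Let $R=\overline O\cap\{t\le t_0,\ y_1\le y\le y_3\}$. By (8), $H<k$ on the two lateral sides of $R$. The set $R\cap\partial O$ is either empty or a segment joining these sides, so $H<k$ there too. Hence $u=(H-k)_+\mathbf 1_R$ is Lipschitz on $\{t\le t_0\}$.

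Let $M(t)=\max_yu(t,y)$. If $M(t)>0$, then any maximizer lies in $O$, strictly between the lateral sides. The hypothesis then gives $M(s)\ge M(t)$ for $s<t$ close to $t$. By continuity, $M(t)\ge M(t_0)>0$ for all $t\le t_0$. Now (8) yields
$$\frac d{dt}\int u\,dy\ge L^{-2}\int(\partial_yu)^2dy\ge\frac{M(t_0)^2}{L^2(y_3-y_1)}\qquad\text{for a.e. }t<t_0 .$$
This makes $\int u\,dy$ negative for very negative $t$, which is impossible.

The map $h\mapsto-h(-t,-x)$ preserves the hypotheses, with $O$ replaced by $-O$, and sends $H$ to $-H(-t,-x)$. So the middle one of three values cannot lie strictly below the other two either. Thus each $H_a(t,\cdot)$ is monotone on each time slice of $O$. By Lemma 3(b), $p$ is constant on each slice. Finally, $\partial_tp=-\partial_xf(p)=0$. ∎

We use two standard facts about the one-dimensional Hausdorff measure $\mathcal H^1$. Call a planar set *invisible* if its orthogonal projection on almost every line through the origin is Lebesgue-null.

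**(G1)** [AFP, Theorem 2.56 and its consequences]. Let $m$ be a Radon measure on an open subset of $\mathbb R^2$. The Borel set where $\limsup_{\rho\to0}m(B_\rho(z))/\rho>0$ has $\sigma$-finite $\mathcal H^1$ measure. For any Borel set $\Gamma$, we have $m(B_\rho(z)\setminus\Gamma)=o(\rho)$ at $\mathcal H^1$-a.e. $z\in\Gamma$.

**(G2)** (Besicovitch; [M, Theorems 15.6, 15.21 and 18.1]). A planar Borel set of $\sigma$-finite $\mathcal H^1$ measure is contained in the union of countably many $C^1$ arcs and an invisible set.

A *blow-up* of $h$ at $z$ is a locally uniform limit $h^\infty$ of $(h(z+\rho\,\cdot)-h(z))/\rho$ along a sequence $\rho\to0$. Blow-ups exist at every point with $t>0$.

**Lemma 7.** *Let $h$ be admissible. Outside an invisible set $Z$, every blow-up has the form*
$$h^\infty(t,x)=p^\pm x-f(p^\pm)\,t\quad\text{for }\pm(x-\sigma t)\ge0,\qquad\text{with } V(p^-)\le V(p^+).$$
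*Here $\sigma\in\mathbb R$, and the states $p^\pm\in\mathcal P$ may coincide.*

*Proof.* If $m_a(B_\rho(z))=o(\rho)$ for all $a\in\mathbb A$, then (A1) shows that blow-ups at $z$ satisfy Lemma 6 with $O=\mathbb R^2$.

By (G1) and (G2), the remaining points lie on countably many $C^1$ arcs $\Gamma$, apart from an invisible set. At $\mathcal H^1$-a.e. $z\in\Gamma$, the restriction $h|_\Gamma$ is differentiable and $m_a(B_\rho(z)\setminus\Gamma)=o(\rho)$ for all $a$. Add the exceptional points and the endpoints of the arcs to the invisible set.

At any other $z\in\Gamma$, a blow-up is linear on the tangent line, and Lemma 6 applies on both sides of that line. If the line is $t=0$, continuity forces the two states to agree. This gives the stated form. It remains to prove the inequality when $d=p^+-p^-\ne0$.

Put $p^\xi=p^-+\xi d$. Continuity of $h^\infty$ gives $f(p^+)-f(p^-)=\sigma d$. Since $f$ is quadratic,
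$$f(p^\xi)-\sigma p^\xi=f(p^-)-\sigma p^-+\xi(1-\xi)V(d)\,d .\tag{9}$$
Let $(\eta,q)$ be the pair (7) or one of the pairs in (3). It satisfies $dq=d\eta\circ df$ along the open segment, except at one point at most. So (9) and an integration by parts give
$$\big[q-\sigma\eta\big]_{p^-}^{p^+}=V(d)\Big(2\int_0^1\eta(p^\xi)\,d\xi-\eta(p^-)-\eta(p^+)\Big).$$
By Lemma 4, the inequalities in (A2) pass to the blow-up. For those pairs the left side is therefore at most $0$.

The bracket on the right is negative unless the convex function $\eta$ is affine on the segment. The Boltzmann entropy is not affine there. By Lemma 3(b), neither is $|S_a|$ for some $a\in\mathbb A$. Hence $V(d)\ge0$. ∎

**Lemma 8 (viscosity property).** *Let $h$ be admissible and let $\varphi$ be $C^1$ near $(t_0,h(z_0))$, where $z_0=(t_0,x_0)$ and $t_0>0$. Suppose $\Phi(z)=\varphi(t,h(z))$ has a local maximum at $z_0$, and write $(\lambda,\ell)=\nabla\varphi(t_0,h(z_0))\in\mathbb R\times\mathbb R^N$. Let $F$ be the face of $\mathcal P$ on which $p_c=0$ for every $c$ such that $h_c$ is constant near $z_0$. Then some $p\in F$ satisfies*
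$$\ell\cdot p=0,\qquad \ell\cdot f(p)\le\lambda .$$

*Proof.* Let $\mathcal B$ be the set of pairs $(\lambda',\ell')$ for which no such $p$ exists. It is open, and it is preserved when $\lambda'$ decreases. Suppose $(\lambda,\ell)\in\mathcal B$.

Since $x=\mathbf 1\cdot h$, we may subtract $|z-z_0|^2$ and assume that the maximum is strict. Let $\Lambda$ be a local Lipschitz constant of $\Phi$. By compactness there is $\rho\in(0,1)$ such that $z_0$ is the only maximizer in $B_{3\rho}(z_0)$ and
$$\nabla\varphi(t,h(z))-\mu\,(1,\theta\mathbf 1)\in\mathcal B\qquad\text{for } z\in B_{3\rho}(z_0),\ 0\le\mu\le\Lambda,\ |\theta|\le\rho .\tag{10}$$
We also take $\rho$ so small that the components defining $F$ are constant in this ball.

Fix such a $\theta$. Put $\tau(z)=t+\theta(x-x_0)$ and, for $|s-t_0|<\rho$,
$$M(s)=\max\{\Phi(z):\tau(z)=s,\ |x-x_0|\le\rho\}.$$
The function $M$ is $\Lambda$-Lipschitz and has a strict maximum at $t_0$. For $s$ near $t_0$, the maximizers satisfy $|x-x_0|<\rho$. For a set of such $s<t_0$ of positive measure, $\mu=M'(s)$ exists and lies in $[0,\Lambda]$.

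Let $z$ be a maximizer for such an $s$. Then
$$\Phi(z')-\Phi(z)\le\mu\,(\tau(z')-\tau(z))+o(|z'-z|).$$
So every blow-up at $z$ satisfies $\lambda't+\ell'\cdot h^\infty\le0$ on $\mathbb R^2$, where $(\lambda',\ell')$ is the vector in (10).

If $z\notin Z$, Lemma 7 applies, with $p^\pm\in F$. Restricting the last inequality to the lines $x=\sigma t$ and $t=0$ gives
$$\lambda'=\ell'\cdot(f(p^-)-\sigma p^-),\qquad \ell'\cdot p^-\ge0\ge\ell'\cdot p^+ .$$
Choose $\xi\in[0,1]$ with $\ell'\cdot p^\xi=0$. By (9),
$$\ell'\cdot f(p^\xi)=\lambda'+\xi(1-\xi)V(d)\,\ell'\cdot d\le\lambda',$$
which contradicts (10). Hence $z\in Z$.

We have shown that $\tau(Z)$ has positive outer measure for every $|\theta|\le\rho$. This contradicts the invisibility of $Z$. ∎

## 4. Uniqueness

**Proposition 9.** *Two admissible solutions $h,\tilde h$ with the same initial value coincide.*

*Proof.* For $i<j$, let $\mathcal C_{ij}$ be the set of $d\in\mathbb R^N$ with $d_i>0>d_j$ and $d_c=0$ for $i<c<j$. For such $d$, the function $-S_a(d)$ tends to $+\infty$ at both ends of $(v_i,v_j)$. Define
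$$\gamma_{ij}(d)=\min_{v_i<a<v_j}\big(-S_a(d)\big).$$
Fix $z_0=(t_0,x_0)$ with $t_0>0$, and put $d(z)=\tilde h(z_0)-h(z)$. We claim that for all $z=(t,x)$ and all $i<j$,
$$d(z)\in\mathcal C_{ij}\quad\Longrightarrow\quad\gamma_{ij}(d(z))\le t_0-t .\tag{11}$$

**Step 1: the case $t=0$.** Here $t_0+S_a(d(z))=\tilde H_a(z_0)-\tilde H_a(z)$. Suppose $a$ is not real but $S_a(d(z))$ is real. By Lemma 5 for $\tilde h$, the points $z$ and $z_0$ have the same $y$ coordinate, and so $-S_a(d(z))\le t_0$.

Suppose $\gamma=\gamma_{ij}(d(z))>t_0$. By the open mapping theorem, $-S_a(d(z))$ takes values in $(t_0,\gamma)$ at complex points $a$ arbitrarily close to a minimizer. These points cannot be real. This is a contradiction.

For $t>0$ we use induction on $j-i$. Let $U=\{z:d(z)\in\mathcal C_{ij}\}$, and let $\Psi=\gamma_{ij}(d)+t-t_0$ on $U$.

**Step 2: a point $z\in U$ with $\Psi(z)>0$ is interior to $U$.** By Step 1, $t>0$. If $j=i+1$, the conditions defining $U$ are open and there is nothing more to prove.

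Otherwise suppose $z_k\to z$ with $z_k\notin U$. For large $k$, some entry of $d(z_k)$ strictly between $i$ and $j$ is nonzero. Along a subsequence, $d(z_k)\in\mathcal C_{i'j'}$ for a fixed pair with $i\le i'<j'\le j$ and $j'-i'<j-i$. Let $a_k\in(v_{i'},v_{j'})$ be minimizers. We may assume $a_k\to a$, and we have
$$\gamma_{i'j'}(d(z_k))=\sum_c\frac{d_c(z_k)}{a_k-v_c}.$$
Among the terms with $i<c<j$, those with $c\in\{i',j'\}$ are positive, those with $i'<c<j'$ vanish, and the rest tend to $0$. The sum of all other terms tends to $-S_a(d(z))$, or to $+\infty$ if $a\in\{v_i,v_j\}$. Hence
$$\gamma_{ij}(d(z))\le\liminf_k\gamma_{i'j'}(d(z_k))\le t_0-t$$
by the induction hypothesis. This contradicts $\Psi(z)>0$.

**Step 3: $\Psi\le0$ on $U$.** Suppose not. On $U$ define
$$P=\frac1{d_i}-\frac1{d_j}+(L+1)t+\sqrt{1+x^2}.$$
Choose $\varepsilon>0$ so that $\arctan\Psi-\varepsilon P$ is positive somewhere. The set $U_\varepsilon=\{z\in U:\varepsilon P\le2\}$ is compact. For $z\in U_\varepsilon$, all minimizers $a$ lie in a fixed nondegenerate compact interval $I\subset(v_i,v_j)$. The smooth functions
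$$\gamma^\beta(d)=-\frac1\beta\log\int_I\exp\Big(\beta\sum_{c\le i\text{ or }c\ge j}\frac{d_c}{v_c-a}\Big)da$$
converge to $\gamma_{ij}$ uniformly on $d(U_\varepsilon)$ as $\beta\to\infty$.

Consider
$$\Phi=\arctan\big(\gamma^\beta(d)+t-t_0\big)-\varepsilon P .$$
It is negative on $U\setminus U_\varepsilon$. For large $\beta$, it therefore attains a positive maximum over $U$, at a point where $\Psi>0$. By Step 2 this point is interior to $U$. So it is a local maximum of $\Phi$, and $h_c$ is constant near it for $i<c<j$.

Regard $\Phi$ as a function of $(t,h)$. Its gradient at this point is
$$\lambda=\vartheta-\varepsilon(L+1),\qquad \ell=\ell'-\zeta\mathbf 1,$$
where $\vartheta>0$ is the derivative of $\arctan$ and $|\zeta|\le\varepsilon$. For vectors $w$ with $w_c=0$ for $i<c<j$,
$$\ell'\cdot w=\vartheta\int_IS_a(w)\,\nu(da)-\alpha_iw_i+\alpha_jw_j ,$$
where $\nu$ is a probability measure, $\alpha_i=\varepsilon/d_i^2$ and $\alpha_j=\varepsilon/d_j^2$.

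Lemma 8 gives $p\in\mathcal P$ with $p_c=0$ for $i<c<j$, such that $\ell'\cdot p=\zeta$ and $\ell'\cdot f(p)\le\lambda$. The function $S_a(p)$ is continuous and increasing on $(v_i,v_j)$. So there is $a_*\in[v_i,v_j]$ with $(a-a_*)S_a(p)\ge0$ on that interval. By (4),
$$\ell'\cdot f(p)=\vartheta+(a_*-V(p))\,\zeta+\vartheta\!\int(a-a_*)S_a(p)\,\nu(da)+\alpha_ip_i(a_*-v_i)+\alpha_jp_j(v_j-a_*).$$
The last three terms are nonnegative. Thus $\ell'\cdot f(p)\ge\vartheta-L\varepsilon>\lambda$, a contradiction. This proves (11).

**Step 4: conclusion.** Let $d=\tilde h(z_0)-h(z_0)$, so that $\sum_cd_c=0$. We show that $S_a(d)$ has a zero between any two consecutive poles $v_i<v_j$.

If $d_i$ and $d_j$ have the same sign, this follows from the intermediate value theorem. If $d_i>0>d_j$, it follows from (11) at $z=z_0$. If $d_i<0<d_j$, exchange the roles of $h$ and $\tilde h$. Now (Z) gives $d=0$. ∎

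## 5. Proof of Theorem 1

**Uniqueness.** By Proposition 9, it suffices to show that (3) implies (A1). Write $H=H_a$, and consider the vector field $W=(|S_a|,(a-V)|S_a|)$. By (3), $\operatorname{div}_{t,x}W=-m_a$ for a nonnegative Radon measure $m_a$. By (5), $\nabla H\cdot W=0$. Hence $\operatorname{div}(\Theta(H)W)=-\Theta(H)m_a$ for smooth $\Theta$.

Fix $z=(t,x)$, $s$, and $\varepsilon\in(0,1)$, and let $\bar m=m_a(\mathrm{Box}(z,s))$. For $\tau$ between $s$ and $t$ put
$$I_\tau=\{y:|y-x|\le L|t-\tau|+\varepsilon|t-s|\}.$$
Take $k>\max_{I_s}H(s,\cdot)$, and let $0\le\Theta\le1$ vanish on $(-\infty,k]$. Integrate the divergence identity over the part of this trapezoid between times $s$ and $\tau$. The field vanishes near the base at time $s$. The lateral terms have a favourable sign because $|a-V|\le L$.

Letting $\Theta\uparrow\mathbf 1_{(k,\infty)}$, we find that $u=(H-k)_+$ satisfies
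$$\int_{I_\tau}|\partial_xu|\,dx\le\bar m .$$
This holds for a.e. $\tau$, and then for all $\tau$ by lower semicontinuity. Since $|\partial_tu|\le L|\partial_xu|$, we also have $\int_{I_t}u(t,\cdot)\le L|t-s|\bar m$. Therefore $u(z)\le(1+L/(2\varepsilon))\bar m$.

The same argument applies to $-H$. Since $H$ is Lipschitz, (A1) follows after rescaling $\varepsilon$.

**Lax's inequalities imply (3).** Let $\psi\ge0$ be smooth and supported in some $(v_c,v_{c+1})$. By (4), the functions $\int\psi(a)|S_a(p)|\,da$ and $\int\psi(a)(a-V(p))|S_a(p)|\,da$ form a convex entropy pair. They are smooth in $p$ by the implicit function theorem, because $\partial_aS_a(p)>0$. Letting $\psi$ tend to a point mass gives (3).

**Existence.** Solve $\partial_tp^\varepsilon+\partial_xf(p^\varepsilon)=\varepsilon\partial_x^2p^\varepsilon$ with smooth data in the interior of $\mathcal P$ that converge to $p^{\rm in}$ in $L^1$. Each $p_c^\varepsilon$, and also $\sum_cp^\varepsilon_c-1$, solves a linear parabolic equation. So the solution stays in the interior of $\mathcal P$ and is global. The entropy (7) gives $\varepsilon\iint|\partial_xp^\varepsilon|^2\le\log N$.

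The potentials $h^\varepsilon$ therefore satisfy $\partial_th^\varepsilon+f(p^\varepsilon)=\varepsilon\partial_xp^\varepsilon\to0$ in $L^2_{\rm loc}$. They are uniformly Lipschitz in $x$, so a subsequence converges locally uniformly to a height function $h$ with initial value $h^{\rm in}$.

Moreover, $\partial_tH^\varepsilon_a+(a-V)\partial_xH^\varepsilon_a=\varepsilon\partial_x^2H^\varepsilon_a$. For $s<t$, the diffusion representation of this equation gives $H_a^\varepsilon(t,x)=\mathbf E H_a^\varepsilon(s,X)$, where $|X-x|\le L(t-s)+\sqrt{2\varepsilon}\,|B_{t-s}|$ and $B$ is a Brownian motion. In the limit, $\Delta_a(z,s)=0$ for $s<t$.

By (C), $h$ is a solution. By Lemma 4, $p^\varepsilon\to p$ strongly. Hence $p$ satisfies Lax's inequality, including the initial term, for every convex $C^2$ pair. In particular it satisfies (3). By uniqueness, every entropy solution arises in this way, which proves the remaining implication. ∎

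## 6. Proof of Theorem 2

Put $K=1+\kappa$, so that $K/n\to0$. Extend configurations periodically to $\mathbb Z$.

### 6.1 Microscopic heights

Define $h^n$ by $h^n(0,0)=0$ and
$$h^n(t,\tfrac jn)-h^n(t,\tfrac{j-1}n)=\tfrac1n e_{\omega_j(t)} ,$$
with the rule that an exchange at $(j,j+1)$ changes only the values at the sites $j+n\mathbb Z$. Interpolate linearly in $x$. Then $h^n$ is $1$-Lipschitz in $x$ and $\sum_ch^n_c=x$.

Let $\iota_j=r(\omega_j,\omega_{j+1})(e_{\omega_j}-e_{\omega_{j+1}})$. By (1), its mean under $p\otimes p$ is $f(p)$. The drift of $h^n(t,j/n)$ is $-\iota_j+\kappa(e_{\omega_{j+1}}-e_{\omega_j})$.

Let $\psi$ be smooth, with compact support in $x$. By summation by parts, the process $\frac1n\sum_j(\psi h^n)(t,j/n)$ has drift
$$\frac1n\sum_j\big(\partial_t\psi\,h^n-\psi\,\iota_j\big)+O(\kappa/n).\tag{12}$$
Its martingale part has variance $O(K/n^2)$ on bounded time intervals.

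Take for $\psi$ narrow probability densities in $x$, and use Doob's inequality and the Lipschitz bound in $x$. Two facts follow, for any initial law. First, the supremum of $|h^n|$ on a compact set is bounded in $L^2$. Second, there is $C_0$ such that, for every $\delta>0$ and every compact set, with probability tending to one,
$$|h^n(t,x)-h^n(s,x)|\le C_0|t-s|+\delta\quad\text{on that set.}$$

Let $\operatorname{dist}$ be a metric for locally uniform convergence. Let $\mathcal K$ be the compact set of height functions that are $C_0$-Lipschitz in time and have periodic gradient and initial value $h^{\rm in}$. Then
$$\operatorname{dist}(h^n,\mathcal K)\to0\quad\text{in probability.}\tag{13}$$

Call $h\in\mathcal K$ a *cluster point* if $\limsup_n\mathbf P(\operatorname{dist}(h^n,h)\le\delta)>0$ for every $\delta>0$. In Sections 6.2–6.5 we fix a cluster point $h$, write $p=\partial_xh$, and prove that $h$ is admissible.

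### 6.2 Conditioning and the Dirichlet form

Along a subsequence there are $\delta_n\to0$ such that the events $E_n=\{\operatorname{dist}(h^n,h)\le\delta_n\}$ have probability at least $\sqrt{K/n}$. Let $\mathbf P_{\rm u}$ be the law of the process started from the uniform measure. Set
$$\mathbf Q=(1-\tfrac1n)\,\mathbf P(\,\cdot\mid E_n)+\tfrac1n\mathbf P_{\rm u},\qquad \mathbf P'=\tfrac12(\mathbf P+\mathbf P_{\rm u}).$$
Then $\mathbf P'$ is a law of our Markov process, and $\mathbf Q\le2\sqrt{n/K}\,\mathbf P'$.

Until Section 6.6, $\mathbf E$ denotes expectation under $\mathbf Q$, and $\mu_t$ is the law of $\omega(t)$ under $\mathbf Q$. The numbers $\mu_t(\omega)$ are positive and, for fixed $n$, Lipschitz in $t$. We have three properties.

**(Q1)** $\mathbf E\sup|h^n-h|^2\to0$, with the supremum over any compact set.

**(Q2)** A random variable with second moment $O(K/n)$ under $\mathbf P'$ tends to $0$ in $L^2(\mathbf Q)$.

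**(Q3)** Let $A_n=\log(2\sqrt{n/K})$. For $F(t,\omega)$ Lipschitz in $t$,
$$\mathbf EF(t_2,\omega(t_2))-\mathbf EF(t_1,\omega(t_1))\le A_n+\int_{t_1}^{t_2}\mathbf E\big[\partial_tF+e^{-F}\mathcal Ge^F\big]dt .$$

Property (Q3) is Jensen's inequality $\mathbf E\log\mathcal M\le\log\mathbf E\mathcal M\le A_n$, applied to the exponential $\mathbf P'$-martingale $\mathcal M$ of $F$.

Define $D_j(t)=\sum_\omega\big(\sqrt{\mu_t(\omega^j)}-\sqrt{\mu_t(\omega)}\big)^2$ and $c_j(\omega)=r(\omega_j,\omega_{j+1})+\kappa$. By (1),
$$\sum_\omega c_j(\omega)\big(\mu_t(\omega^j)-\mu_t(\omega)\big)=\mathbf E\big[v_{\omega_{j+1}}-v_{\omega_j}\big].\tag{14}$$
Also, $c_j(\omega)+c_j(\omega^j)\ge c_*K$ whenever $\omega^j\ne\omega$, for some $c_*>0$, because the $v_c$ are distinct.

Take $F=\frac12\log\mu_t$ in (Q3). Then $\mathbf E\,\partial_tF=0$. Use $\sqrt{xy}-x=\frac12(y-x)-\frac12(\sqrt y-\sqrt x)^2$. The terms (14) telescope, so
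$$\mathbf E\big[e^{-F}\mathcal Ge^F\big]\le-\tfrac14c_*nK\sum_{j=1}^nD_j .$$
Since $-\frac n2\log N\le\mathbf EF\le0$, we obtain the first bound below. The second follows by Cauchy–Schwarz.
$$K\int_0^\infty\sum_{j=1}^nD_j\,dt\le C,\qquad \int_0^T\frac1n\sum_{j=1}^nK\sqrt{D_j}\,dt\le C\sqrt{TK/n}\to0 .\tag{15}$$
Along a further subsequence, the measures $m_n=K\sum_{j\in\mathbb Z}D_j(t)\,dt\otimes\delta_{j/n}$ converge vaguely to a Radon measure $m$.

We need two elementary facts about permutations. First, suppose $\sigma$ permutes at most $2l$ sites inside an interval $W$ of fewer than $n$ sites. Then
$$\sum_\omega\big(\sqrt{\mu_t(\sigma\omega)}-\sqrt{\mu_t(\omega)}\big)^2\le16\,l^2\,|W|\sum_{i\in W}D_i .\tag{16}$$
Indeed, $\sigma$ is a product of at most $2l$ transpositions. Each is a product of adjacent exchanges using each bond at most twice. Apply the triangle inequality in $\ell^2$, then Cauchy–Schwarz.

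Second, we have the *sampling bound*. If $l$ letters with empirical distribution $\bar p$ are put in uniformly random order, then the letters at up to four distinct positions have joint law within $C/l$ of independent samples from $\bar p$.

### 6.3 The maximum principle (A1)

Fix $a\in\mathbb A$, $z_0=(t_0,x_0)$, $s\ne t_0$, $\varepsilon\in(0,1)$, and a sign $\pm$. In this subsection $C$ depends only on the model and on $a$, while $C_\varepsilon$ may also depend on $\varepsilon$.

Put $H^n=\pm(t+S_a(h^n))$ and
$$g_j=\pm\frac1{v_{\omega_j}-a},\qquad u_j=\pm\big(1-S_a(\iota_j)\big).$$
The drift of $H^n(t,j/n)$ is $u_j+\kappa(g_{j+1}-g_j)$. By (4), for every $\bar p\in\mathcal P$,
$$\big|E_{\bar p\otimes\bar p}\,u_j\big|\le L\,\big|E_{\bar p}\,g_j\big| .\tag{17}$$
Choose
$$l=\lceil\varepsilon^{-2}\rceil,\qquad\theta=\frac{\varepsilon}{lK},\qquad M=\lceil K\varepsilon^{-2}\rceil,\qquad R=Ml .$$
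Then $\theta l\le\varepsilon$, $\theta K\le\varepsilon$, $\theta R\ge1/\varepsilon$, $R\le C_\varepsilon K=o(n)$, and $\theta n\to\infty$.

**A smoothed maximum.** Let $0<3\delta<|t_0-s|$. Let $\chi$ be smooth and convex, zero on $(-\infty,\delta/2]$, with slope $1+\max_c|v_c-a|^{-1}$ on $[\delta,\infty)$. For $t$ between $s$ and $t_0$ define
$$\varphi(t,x)=\chi\big(|x-x_0|-L|t-t_0|\big),\qquad\Phi(t)=\frac1{\theta n}\log\Big(\theta\sum_{j\in\mathbb Z}e^{\theta n(H^n-\varphi)(t,j/n)}\Big).$$
Let $w_j$ be the terms of this sum, normalized so that $\sum_jw_j=1$. They depend only on $t$ and $\omega(t)$. They satisfy $|\log(w_{j+1}/w_j)|\le C\theta$, and hence $w_j\le C\theta$.

Where $|j/n-x_0|\ge L|t-t_0|+\delta$, the weights decay outwards by a factor at most $e^{-\theta}$ per site. This has two consequences, both uniform in $t$ and $\omega$:

- the total weight outside $I=\{j:|j/n-x_0|\le L|t_0-s|+2\delta\}$ is $o(1)$;
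- $\Phi(t)=\max_x(H^n-\varphi)(t,x)+O\big(\log(\theta n)/(\theta n)\big)$.

Let $W_j=\sum_{k\in\mathbb Z}w_{j+kn}$. An exchange at $(j,j+1)$ changes $\Phi$ by
$$\frac1{\theta n}\log\Big(1+W_j\big(e^{\theta(g_{j+1}-g_j)}-1\big)\Big)=\frac{W_j}n\big(g_{j+1}-g_j+O(\theta)\big).$$
So the martingale part of $\Phi$ has variance $O(K/n)$ under $\mathbf P'$. Summation by parts gives $\kappa\sum_jw_j(g_{j+1}-g_j)=O(\kappa\theta)$. Therefore the drift of $\Phi$ is
$$\sum_jw_j\big(u_j-\partial_t\varphi(t,j/n)\big)+O(\varepsilon).\tag{18}$$

**Block averages.** Let $B_j=\{j+1,\dots,j+l\}$. Let $\bar g_j$ be the average of $g_i$ over the sites of $B_j$, and $\bar u_j$ the average of $u_i$ over its $l-1$ bonds. Define the bounded nonnegative functions
$$X_{j,0}=\big(|\bar u_j|-L|\bar g_j|\big)_+,\qquad X_{j,k}=|\bar g_j-\bar g_{j+kl}|\quad(1\le|k|\le M).$$
Since $\theta l\le\varepsilon$, replacing $u_j$ by $\bar u_j$ in (18) costs $O(\varepsilon)$.

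By the definition of the weights,
$$\frac1M\sum_{k=0}^{M-1}\bar g_{j+kl}-\partial_x\varphi(t,\tfrac jn)=\frac1{\theta R}\log\frac{w_{j+R}}{w_j}+o(1),$$
$$\partial_x\varphi(t,\tfrac jn)-\frac1M\sum_{k=1}^{M}\bar g_{j-kl}=\frac1{\theta R}\log\frac{w_{j-R}}{w_j}+o(1).$$
Using $\log y\le y$, we deduce
$$\big|\bar g_j-\partial_x\varphi(t,\tfrac jn)\big|\le\frac1M\sum_{k\ne0}X_{j,k}+\varepsilon\,\frac{w_{j+R}+w_{j-R}}{w_j}+o(1).$$
Multiply by $w_j$ and sum over $j$. This gives
$$\Big|\sum_jw_ju_j\Big|\le L\sum_jw_j\,|\partial_x\varphi(t,\tfrac jn)|+\mathcal E+C\varepsilon+o(1),\tag{19}$$
where
$$\mathcal E=\sum_{j\in I}w_j\Big(X_{j,0}+\frac LM\sum_{k\ne0}X_{j,k}\Big).$$

**The mean of $\mathcal E$.** Let $\sigma$ be a uniformly random permutation of $B_j\cup B_{j+kl}$. By the sampling bound, the block averages of $\sigma\omega$ have variance $O(1/l)$. Their means are within $O(1/l)$ of the product expectations at the empirical distribution of $\omega$ on $B_j\cup B_{j+kl}$. Using (17) when $k=0$, we conclude that for every $\omega$ the $\sigma$-average of $X_{j,k}(\sigma\omega)$ is at most $Cl^{-1/2}\le C\varepsilon$.

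Such a permutation changes each spatial increment of $nH^n$ by at most $Cl$. Since $\theta l\le1$, it changes $w_j$ by at most a factor $C$. Now use
$$\mu_t(\omega)\le2\mu_t(\sigma\omega)+2\big(\sqrt{\mu_t(\sigma\omega)}-\sqrt{\mu_t(\omega)}\big)^2 .$$
Multiply by $w_jX_{j,k}(\omega)$, sum over $\omega$, and average over $\sigma$. With $w_j\le C\theta$ and (16), we obtain
$$\mathbf E[w_jX_{j,k}]\le C\varepsilon\,\mathbf Ew_j+C\theta l^2R\sum_{|i-j|\le2R}D_i .$$
Since $\theta l^2R^2\le C_\varepsilon K$, summing over $j\in I$ gives, for large $n$,
$$\int_{s\wedge t_0}^{s\vee t_0}\mathbf E\,\mathcal E\,dt\le C\varepsilon|t_0-s|+C_\varepsilon\,m_n(\mathrm{Box}(z_0,s)).\tag{20}$$

**Conclusion.** If $s<t_0$, then $\partial_t\varphi=L|\partial_x\varphi|$, and (18)–(19) bound the drift of $\Phi$ above by $\mathcal E+C\varepsilon+o(1)$. If $s>t_0$, then $\partial_t\varphi=-L|\partial_x\varphi|$, and they bound it below by $-\mathcal E-C\varepsilon-o(1)$. In both cases, (Q2) and (20) give
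$$\limsup_n\mathbf E[\Phi(t_0)-\Phi(s)]\le C\varepsilon|t_0-s|+C_\varepsilon\,m(\mathrm{Box}(z_0,s)).$$
By (Q1), the left side is at least
$$\pm H_a(z_0)-\max_{|y-x_0|\le L|t_0-s|}\big(\pm H_a(s,y)\big)-C\delta .$$
The constants do not depend on $\delta$, $z_0$ or $s$. Let $\delta\to0$, use both signs, and rescale $\varepsilon$. This proves (A1) with $m_a=m$.

We have $m(B_\rho(z))=o(\rho)$ at Lebesgue-a.e. $z$. So (C) shows that **$h$ is a solution**.

### 6.4 Strong convergence

We identify a quantity indexed by $j$ with a function of $x$ through $j=\lfloor nx\rfloor$. By (12), (Q1) and (Q2),
$$\mathbf Ee_{\omega_j}\rightharpoonup\partial_xh,\qquad\mathbf E\iota_j\rightharpoonup-\partial_th\qquad\text{weakly-* in }L^\infty .\tag{21}$$
Fix species $b\ne c$ and $\psi\in C_c^\infty((0,\infty)\times\mathbb R)$. Consider
$$F(t)=\frac1n\sum_j(\psi h^n_b)(t,\tfrac jn)\,\mathbf 1_{\{\omega_j=c\}} .$$
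An exchange $(c,c')\to(c',c)$ at $(j,j+1)$, with $c'\ne c$, contributes
$$n^{-2}\big(\partial_x\psi\,h_b^n+\psi\,\mathbf 1_{\{c'=b\}}\big)+O\big(n^{-3}(1+|h^n|)\big)$$
to the change in $F$. The reverse exchange contributes the opposite. The martingale part of $F$ is therefore negligible by (Q2).

Let $\mathbf 1_j^{cb}$ be the indicator of $(\omega_j,\omega_{j+1})=(c,b)$. Up to $o(1)$ in $L^1(\mathbf Q)$, the drift of $F$ is
$$\frac1n\sum_j\Big[\partial_t\psi\,h_b^n\,\mathbf 1_{\{\omega_j=c\}}+\partial_x\psi\,h^n_b\,(\iota_j)_c+\psi\Big((r(c,b)+\kappa)\mathbf 1_j^{cb}-(r(b,c)+\kappa)\mathbf 1_j^{bc}\Big)\Big].$$
Here we dropped $\frac\kappa n\sum_j\partial_x\psi\,h_b^n\,(\mathbf 1_{\{\omega_j=c\}}-\mathbf 1_{\{\omega_{j+1}=c\}})$, which is $O(\kappa/n)$ in $L^1(\mathbf Q)$ by summation by parts.

We have $|\mathbf E\mathbf 1_j^{cb}-\mathbf E\mathbf 1_j^{bc}|\le2\sqrt{D_j}$. By (15) and (1), the mean of the last term may thus be replaced by $\psi\,(v_c-v_b)\mathbf E\mathbf 1_j^{cb}$. Integrate in time and use (Q1), (21) and (6). The result is
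$$(v_c-v_b)\,\mathbf E\mathbf 1_j^{cb}\ \rightharpoonup\ \partial_t(h_b\partial_xh_c)-\partial_x(h_b\partial_th_c)=(v_c-v_b)\,p_bp_c .$$
Hence $\mathbf Q(\omega_j=\omega_{j+1})\rightharpoonup|p|^2$. By (15) and (16), also $\mathbf Q(\omega_{j+i}=\omega_{j+i'})\rightharpoonup|p|^2$ for any fixed $i\ne i'$.

For fixed $l$ put $p^{n,l}(t,x)=\frac1l\sum_{i=1}^le_{\omega_{j+i}(t)}$. Expanding the square gives
$$\limsup_n\ \mathbf E\int_0^T\!\!\int_{\mathbb T}|p^{n,l}-p|^2\,dx\,dt\le T/l .\tag{22}$$

### 6.5 The Boltzmann inequality (A2)

For $j=\lfloor nx\rfloor$ and $p=p(t,x)$ define
$$\epsilon_n^+(t,x)=K\sqrt{D_j}+\max_{0\le k\le n/2}\mathbf E\,\big\|\mathrm{Law}(\omega_j,\omega_{j+1}\mid\omega_{j-k},\dots,\omega_{j-1})-p\otimes p\big\|_1 .$$
Define $\epsilon_n^-$ by reflecting this definition about the site $j$.

We claim that $\epsilon_n^\pm\to0$ in $L^1_{\rm loc}$. Symmetrize $\mu_t$ over the permutations of $\{j,\dots,j+l-1\}$, and let $\bar p$ be the empirical distribution of this block. By (16) and the sampling bound, the maximum above is at most
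$$C_l\sum_{i=j}^{j+l}\sqrt{D_i}+C/l+C\,\mathbf E|\bar p-p| .$$
The claim follows from (15) and (22), letting $n\to\infty$ and then $l\to\infty$.

Pass to a subsequence along which the $L^1$ norms of $\epsilon_n^\pm$ are summable on compact sets. Then, for almost every rectangle $[t_1,t_2]\times[x_1,x_2]$, the functions $\epsilon_n^\pm$ tend to zero in $L^1$ on all four sides. Fix such a rectangle with $x_2-x_1<1/4$.

Let $i=\lfloor nx_1\rfloor$ and $j=\lfloor nx_2\rfloor$, and let $\nu_t$ be the marginal of $\mu_t$ on $\{i,\dots,j\}$. By the chain rule for entropy, at $t=t_1$ and $t=t_2$,
$$\frac1n\sum\nu_t\log\nu_t=\frac1n\sum_{k=i}^j\mathbf E\,\eta\big(\mathrm{Law}(\omega_k\mid\omega_i,\dots,\omega_{k-1})\big)\to\int_{x_1}^{x_2}\eta(p(t,x))\,dx .$$

Apply (Q3) with $F=\zeta\log\nu_t$, where $\zeta=(nK)^{-1/2}$, and divide by $\zeta n$. Note that $A_n/(\zeta n)\to0$ and $K\zeta\to0$. With $\rho_k=\nu_t(\omega^k)/\nu_t(\omega)$, we get
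$$\Big[\int_{x_1}^{x_2}\eta(p)\,dx\Big]_{t_1}^{t_2}\le o(1)+\int_{t_1}^{t_2}\sum_{k=i-1}^{j}\mathbf E\Big[c_k\,\frac{\rho_k^\zeta-1}\zeta\Big]dt .\tag{23}$$

*Interior bonds.* Use $(\rho^\zeta-1)/\zeta\le\rho-1$, and (14) for $\nu_t$. The bonds $i\le k<j$ contribute at most $\mathbf E[v_{\omega_j}-v_{\omega_i}]$. This tends in $L^1(dt)$ to $V(p(t,x_2))-V(p(t,x_1))$.

*The bond $k=j$.* Condition on $\omega_i,\dots,\omega_{j-1}$. Let $\Pi$ be the conditional law of $(\omega_j,\omega_{j+1})$, with marginals $\pi$ and $\pi'$. When this pair equals $(b,c)$,
$$\rho_j=\frac{\pi_c}{\pi_b}\le e^{X_{bc}},\qquad X_{bc}:=\log\frac{\pi_c\vee\pi'_c}{\pi_b},\qquad|X_{bc}|\le\log\frac1{\Pi_{bc}} .$$
For $\zeta\le1/2$, the quantity $\Pi_{bc}X_{bc}^2e^{\zeta|X_{bc}|}$ is therefore bounded. By Taylor's formula, this bond contributes at most
$$\mathbf E\sum_{b,c}(r(b,c)+\kappa)\,\Pi_{bc}X_{bc}+CK\zeta .$$
For the part multiplied by $\kappa$, we have
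$$\sum_{b,c}\Pi_{bc}X_{bc}=\sum_c\big(\pi'_c\log(\pi_c\vee\pi_c')-\pi_c\log\pi_c\big)\le C\sum_c\big|\sqrt{\pi_c}-\sqrt{\pi'_c}\big| .$$
This uses that $y\log y$ is bounded and $y^2\log y$ is Lipschitz on $(0,1]$. Taking marginals decreases the Hellinger distance, so the mean of the right side is at most $C\sqrt{D_j}$. The $\kappa$ part is thus at most $C\epsilon_n^+(t,x_2)$.

The remaining sum $\sum r(b,c)\Pi_{bc}X_{bc}$ extends continuously to all probability vectors $\Pi$, by the bound on $|X_{bc}|$. At $\Pi=p\otimes p$ it equals $-\sum_cf_c(p)\log p_c$. So this bond contributes asymptotically at most $-\sum_cf_c(p)\log p_c$, evaluated at $x_2$.

*The bond $k=i-1$.* The reflected argument gives at most $+\sum_cf_c(p)\log p_c$, evaluated at $x_1$.

Inserting these three bounds in (23), we obtain for almost every such rectangle
$$\Big[\int_{x_1}^{x_2}\eta(p)\,dx\Big]_{t_1}^{t_2}+\Big[\int_{t_1}^{t_2}q(p)\,dt\Big]_{x_1}^{x_2}\le0 .$$
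Average over translates against a nonnegative test function, divide by the area, and let the side lengths tend to zero. This gives $\partial_t\eta(p)+\partial_xq(p)\le0$. Hence **every cluster point is admissible**.

### 6.6 End of the proof

Let $h^*$ be the height function of the entropy solution. It is admissible by Section 5. By Proposition 9, every cluster point equals $h^*$.

So every other point of $\mathcal K$ has a neighbourhood whose probability tends to zero. Compactness of $\mathcal K$ and (13) now give $\operatorname{dist}(h^n,h^*)\to0$ in probability. This proves the first assertion of Theorem 2: for smooth $\psi$ by summation by parts, and for continuous $\psi$ by approximation.

We may now take $h=h^*$ in Section 6.2, along the whole sequence and with $\mathbf P(E_n)\to1$. Then the total variation distance between $\mathbf Q$ and $\mathbf P$ tends to zero, so (22) holds under $\mathbf P$.

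For fixed $l$, the kernel average in Theorem 2 differs uniformly by $o(1)$ from $\mathsf k_n*p^{n,l}$, where $\mathsf k_n(x)=(n/l_n)\,\mathsf k(nx/l_n)$ is an approximate identity. The upper limit of its expected $L^1$ distance from $p$ is therefore at most $\|\mathsf k\|_1T/\sqrt l$. Let $l\to\infty$. ∎
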